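\documentclass[12pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{indentfirst,amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\les}{\lesssim}
\newcommand{\n}[1]{\|#1\|}
\newcommand{\sca}[2]{\langle #1,#2\rangle}
\DeclareMathOperator\curl{curl}
\DeclareMathOperator\dive{div}

\title{\bf Asymptotics of planar Navier-Stokes flows with infinite circulation}
\author{Claude}
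\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study two-dimensional Navier-Stokes flows whose initial velocity decays like $|x|^{b-1}$, $0<b<1$, hence more slowly than the scaling invariant rate. Their Reynolds number tends to infinity with time. We prove that vortices of this kind with radially decreasing vorticity, including the self-similar vortices of Moore and Saffman, are globally asymptotically stable. In the whole plane this holds, up to translations, for every $b$ and for localized perturbations of any size. For $b<2/5$ it holds for arbitrary finite energy perturbations and arbitrary smooth tails of degree $-1$, both in the plane and, under a discrete rotational symmetry, in exterior domains with the no-slip condition. No quantity is assumed to be small.
\end{abstract}

\section{Introduction}

\subsection*{Large time behaviour and decay at infinity.}
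Let $\Om$ be the plane $\R^2$ or a smooth exterior domain in $\R^2$. We consider the problem
\begin{equation}\label{ns}
\partial_tu-\Delta u+u\cdot\nabla u=-\nabla\pi,\quad \dive u=0\quad\text{in }\Om,\qquad u|_{\partial\Om}=0,\qquad u|_{t=0}=u_0,
\end{equation}
and we denote by $\om=\curl u$ the vorticity. What happens for large times is decided by the tail of $u_0$. If $u_0\in L^2$, the energy tends to zero \cite{BM}. Tails of order $1/|x|$ are critical for the scaling. Iftimie, Karch and Lacave \cite{IKL} showed that, in this regime, the flow around an obstacle has the same asymptotics as a flow in the whole plane, provided that the data are small in $L^{2,\infty}$, or are a sufficiently small perturbation of a field in $L^2$. The limiting behaviour may be chaotic \cite{CDW}. Large critical tails generate self-similar solutions \cite{AGKR,GLX}, and there is numerical evidence that these are not unique \cite{AGKR}.

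\subsection*{The Lamb-Oseen vortex.}
The basic result for large data is the theorem of Gallay and Wayne \cite{GW}: a flow in $\R^2$ with integrable vorticity converges to the Lamb-Oseen vortex of the same circulation. In exterior domains, Gallay and Maekawa \cite{GM} obtained convergence for large perturbations of vortices of small circulation. In all these convergence results the Reynolds number $\sqrt t\,\n{u(t)}_{L^\infty}$ stays bounded. This is what allows one to argue by perturbation, or by compactness of the rescaled trajectories.

\subsection*{Vortices with infinite circulation.}
This work is about the remaining regime, in which $u_0$ decays more slowly than $1/|x|$. We write $K(x)=x^\perp/(2\pi|x|^2)$, where $x^\perp=(-x_2,x_1)$, for the Biot-Savart kernel.

\begin{definition}
Let $0<b<1$. A \emph{monotone vortex of order $b$} is a field $U_0=K*\xi_0$, where $\xi_0$ is radial, nonincreasing, and satisfies
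$$c\,(1+|x|)^{b-2}\leq\xi_0(x)\leq C\,(1+|x|)^{b-2}$$
for some $c,C>0$. We set $U(t)=e^{t\Delta}U_0$ and $\xi(t)=e^{t\Delta}\xi_0$.
\end{definition}

The field $U$ solves the Navier-Stokes equations in $\R^2$. Its circulation on the circle of radius $r$ grows like $r^b$, and its Reynolds number grows like $t^{b/2}$. The model is the self-similar flow
\begin{equation}\label{MS}
U^{\alpha,b}(t)=\alpha\, e^{t\Delta}\bigl(|x|^{b-2}x^\perp\bigr),
\end{equation}
used by Moore and Saffman \cite{MS} to describe the trailing vortex of a wing. An elliptically loaded wing corresponds to $b=1/2$.

The usual methods do not apply to such flows. The parabolic rescalings of $u$ are unbounded, the entropy used in \cite{GW} is infinite, and the energy estimate for $u-U$ loses a factor $\exp(Ct^{b/2})$. In exterior domains, global existence is known for bounded data with finite Dirichlet integral \cite{Abe}, while the decay results of \cite{CJ} stop at the critical rate. For the Euler equations, the stability and the uniqueness of power-law vortices are studied in \cite{BC,PL}. The variational approach of Gallay and \v Sver\'ak \cite{GS} concerns integrable vorticities and gives, for the viscous problem, the local stability of the Lamb-Oseen vortex. We know of no earlier result identifying the asymptotics of large perturbations of a vortex with infinite circulation, even for $\Om=\R^2$.

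\subsection*{Results of this work.}
We say that $u$ is \emph{asymptotic to $U$} if there are points $d(t)\in\R^2$ such that
\begin{equation}\label{asymp}
\begin{split}
&\lim_{t\to\infty}t^{\frac{1-b}2}\n{\om(t)-\xi(t,\cdot-d(t))}_{L^2}=0,\\
&\lim_{t\to\infty}t^{\frac{1-b}2-\frac1p}\n{u(t)-U(t,\cdot-d(t))}_{L^p}=0\qquad\text{for all }\ \tfrac2{1-b}<p<\infty .
\end{split}
\end{equation}

\begin{remark}
The norms $\n{\xi(t)}_{L^2}$ and $\n{U(t)}_{L^p}$ are exactly of order $t^{\frac{b-1}2}$ and $t^{\frac{b-1}2+\frac1p}$. Thus \eqref{asymp} says that the relative error tends to zero.
\end{remark}

Our main result, Theorem \ref{main}, concerns the data
$$u_0=U_0+K*\eta_0+v_0,\qquad v_0\in L^2,\qquad \eta_0\in L^r\ \text{ for all }1<r\leq2,$$
with $0<b<2/5$. It states that $u$ is asymptotic to $U$, whatever the sizes of $U_0$, $\eta_0$ and $v_0$. The domain is either the plane, or an exterior domain. In the second case we assume that $\Om$ and $u_0$ are invariant under some nontrivial rotation, for instance $x\mapsto-x$, and then $d(t)=0$. In Theorem \ref{plane} we cover the whole range $0<b<1$ in the plane, for localized perturbations of the vorticity of any size and sign.

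Two consequences are worth pointing out. First, the principle of \cite{IKL}, that the obstacle is invisible at leading order, remains true for these large supercritical flows. Second, $K*\eta_0$ may be any smooth divergence free field which is homogeneous of degree $-1$ at infinity. Hence an arbitrarily weak swirl decaying like $|x|^{b-1}$ erases every such critical tail, however large, and imposes a universal profile.

We do not treat obstacles without symmetry, nor exterior domains for $b\geq2/5$. We obtain no rate in \eqref{asymp} and, without symmetry, no information on $d(t)$.

The proof rests on the following observation. A radially decreasing vorticity maximizes the energy among all less concentrated vorticities. It also maximizes the enstrophy, which is the rate at which energy is lost. Therefore the energy deficit of such a flow with respect to the vortex cannot grow, and it becomes negligible compared with the energy $t^b$ of the vortex core. The first maximality property is the basis of Arnold's stability theory \cite{Ar,GS}. The comparison of concentrations for the vorticity equation comes from Gallagher, Gallay and Lions \cite{GGL}, who combined it with the second moment to characterize the Lamb-Oseen vortex.

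The difficulty is that the energy is infinite, and that neither a finite energy perturbation nor the vorticity created at the wall obeys the comparison principle. We truncate the energy at a large scale and estimate its flux, in the spirit of \cite{CET}. We control the additional vorticity by duality, with a bound on the gradient of a passive scalar which is polynomial in the Reynolds number, with a small exponent. This bound uses a functional of increments related to those of \cite{CDL,BJ}.

Section \ref{prel} contains the estimates common to both theorems and a criterion for \eqref{asymp}. Theorem \ref{main} is proved in Section \ref{secmain} and Theorem \ref{plane} in Section \ref{secplane}.

\section{Preliminaries}\label{prel}

\subsection*{Notation}
Functions on $\Om$ are extended by zero, $\n\cdot_p$ is the norm of $L^p(\R^2)$, and $\sca\cdot\cdot$ is the scalar product of $L^2(\R^2)$. We write $G_t$ for the heat kernel, $\nabla^\perp=(-\partial_2,\partial_1)$, and $\mathbb P$ for the Leray projector onto $L^2_\sigma(\Om)$. The constants hidden in $\les$ may depend on $\Om$, on the data and on fixed exponents, but not on time variables. We fix $R_0\geq1$ with $\R^2\setminus\Om\subset B_{R_0/2}$, we put $B=B_{R_0}$, and we fix a radial $\chi\in C_c^\infty(B)$ equal to $1$ on $B_{R_0/2}$.

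Given a rotation $Q$ of angle $2\pi/j$, $j\geq2$, we call \emph{symmetric} the functions with $\vp(Qx)=\vp(x)$ and the vector fields with $w(Qx)=Qw(x)$. A symmetric vector field has zero mean on each disc $B_R$, so that
\begin{equation}\label{poinc}
\n w_{L^2(B_R)}\leq CR\n{\nabla w}_{L^2(B_R)} .
\end{equation}

The following hypothesis is in force throughout.

\medskip
\noindent{\bf (H)} \emph{$U_0$ is a monotone vortex of order $b$. The field $u_0$ is divergence free in $\R^2$ and vanishes outside $\Om$. It has the form $u_0=y_0+v_0$, where $y_0=U_0+K*\eta_0$, $v_0\in L^2$, and $\eta_0\in L^r$ for all $1<r\leq2$. If $\Om\neq\R^2$, then $Q\Om=\Om$ and $u_0$ is symmetric.}
\medskip

When $u_0$ is symmetric, we average over the rotations so that $\eta_0$ and $v_0$ are symmetric too. Note that $K*\eta_0\in L^p$ for all $2<p<\infty$. From the definition of $U_0$,
\begin{equation}\label{Ubound}
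|U(t,x)|\les(1+|x|+\sqrt t)^{b-1},\qquad|\nabla U(t,x)|\les(1+|x|+\sqrt t)^{b-2}.
\end{equation}
Consequently, for $t\geq0$ and $p>2/(1-b)$,
\begin{equation}\label{ybound}
\n{\nabla e^{t\Delta}y_0}_2\les(1+t)^{\frac{b-1}2},\qquad
\n{e^{t\Delta}y_0}_p\les(1+t)^{\frac{b-1}2+\frac1p},\qquad
\n{y_0-e^{t\Delta}y_0}_2\les(1+t)^{\frac b2},
\end{equation}
where $p=\infty$ is allowed if $t\geq1$. Finally, we set
$$\beta=\frac{2b}{2-b},\qquad N(t)=\n{\om(t)}_2=\n{\nabla u(t)}_2 .$$

\subsection*{Convection-diffusion equations}
Let $g\geq0$ be radial and nonincreasing. We write $f\prec g$ if $f\geq0$ and $\int_Ef\leq\int_{E^*}g$ for every set $E$ of finite measure. Here $E^*$ is the centred disc with the same measure as $E$, and $f^*$ denotes the symmetric decreasing rearrangement of $f$. The set of such $f$ is convex and invariant under translations. If $f\prec g$, then
\begin{equation}\label{prec}
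\n f_p\leq\n g_p,\qquad \int fh\leq\int gh^*\quad\text{for }h\geq0,\qquad e^{s\Delta}f\prec e^{s\Delta}g,
\end{equation}
see \cite{ALT} and \cite[Section 4]{GGL}.

\begin{proposition}\label{cd}
Let $a\in L^2_{\rm loc}([0,\infty);L^\infty(\R^2))$ be divergence free, and let $\theta$ solve $\partial_t\theta+a\cdot\nabla\theta=\Delta\theta$ in $\R^2$ with $\theta(0)\in L^2$.
\begin{itemize}
\item[(i)] For $1\leq q\leq p\leq\infty$ we have $\n{\theta(t)}_p\leq Ct^{\frac1p-\frac1q}\n{\theta(0)}_q$, with $C$ independent of $a$.
\item[(ii)] If $\theta(0)\geq0$ is radial and nonincreasing, then $\theta(t)\prec e^{t\Delta}\theta(0)$.
\end{itemize}
\end{proposition}

Part (i) is Nash's estimate, see \cite{CL}. Part (ii) is proved in \cite[Section 4]{GGL} for smooth drifts and rapidly decaying data. The general case follows by approximation, thanks to the $L^2$ estimate for the difference of two solutions.

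\subsection*{The solution and a first bound}
For $R\geq R_0$, let $\psi_R$ be the stream function of $Y_R=e^{R^2\Delta}y_0$ with $\psi_R(0)=0$, and put
$$V_R=Y_R-\nabla^\perp\bigl(\chi(R_0x/R)\psi_R\bigr).$$
This smooth divergence free field vanishes near the obstacle. By \eqref{ybound},
$$\n{V_R}_\infty+R\n{\nabla V_R}_\infty+\n{\nabla V_R}_2\les R^{b-1},\qquad\n{y_0-V_R}_2\les R^b,$$
and $\nabla^2V_R\in L^2$. The classical two-dimensional theory (see \cite{So}), applied to the equation for $u-V_R$, gives a unique global solution of \eqref{ns} with
$$u-V_R\in C([0,\infty);L^2_\sigma(\Om))\cap L^2_{\rm loc}([0,\infty);H^1_0(\Om)).$$
It does not depend on $R$. For $t>0$, $u-V_R$ is a smooth function of time with values in $H^2(\Om)$. If $u_0$ is symmetric, so is $u(t)$.

The next bound follows from a splitting of the data, as in Calder\'on \cite{Ca}.

\begin{lemma}\label{crude}
For all $t\geq0$ we have $\ \n{u(t)-e^{t\Delta}y_0}_2^2+\int_0^tN^2\les(1+t)^\beta$.
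\end{lemma}

\begin{proof}
The field $w=u-V_R$ satisfies
$$\frac12\frac d{dt}\n w_2^2+\n{\nabla w}_2^2=-\int(w\cdot\nabla V_R+V_R\cdot\nabla V_R)\cdot w-\int\nabla V_R:\nabla w .$$
Hence $\frac d{dt}\n w_2^2+\n{\nabla w}_2^2\les R^{b-2}(\n w_2^2+R^{2b})$. By the Gronwall lemma, $\n{w(t)}_2^2+\int_0^t\n{\nabla w}_2^2\les R^{2b}$ for $t\leq R^{2-b}$. We take $R=R_0(1+t)^{1/(2-b)}$ and use \eqref{ybound}, noting that $b\leq\beta$.
\end{proof}

We put $v=u-U$. It is the sum of $e^{t\Delta}K*\eta_0$ and of the field estimated in Lemma \ref{crude}. By the Sobolev embedding,
\begin{equation}\label{vell}
\n{v(t)}_\ell\les(1+t)^{\beta/2}+N(t)\qquad\text{for }2<\ell<\infty .
\end{equation}

\subsection*{The truncated energy}
For $\tau\geq1$ and $f\in L^2$ we define
$$E_\tau(f)=\int_0^\tau\n{e^{s\Delta/2}f}_2^2\,ds=\sca f{k_\tau*f},\qquad k_\tau=\int_0^\tau G_s\,ds .$$
This is the energy carried by the scales smaller than $\sqrt\tau$. It is a nonnegative quadratic form, and $E_\tau(\curl w)\leq\n w_2^2$, $E_\tau(\xi(t))\les\tau^b$. We study the deficit
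$$D(t)=E_\tau(\xi(t))-E_\tau(\om(t)).$$

\begin{lemma}\label{deficit}
Let $0<\sigma<(1-b)/6$ and $1/\ell=1/2-\sigma$. For $t>0$ and $\tau\geq1$,
\begin{equation*}
D'\leq2\bigl(\n\om_2^2-\n\xi_2^2\bigr)+C\tau^{b-1}+C\tau^{3\sigma-1}\bigl(\tau^{b/2}+\n v_\ell\bigr)\n v_\ell^2+C\tau^{-1/2}NZ .
\end{equation*}
Here $Z=0$ if $\Om=\R^2$, and $Z=\n{\partial_tu}_2+\n{\nabla u}_{L^2(B)}+\n{\nabla u}^2_{L^2(B)}$ otherwise.
\end{lemma}

\begin{proof}
We write $w_\tau=e^{\tau\Delta}w$ for any $w$. Since $\nabla^\perp k_\tau*\om=u_\tau-u$, we have $\frac d{dt}E_\tau(\om)=2\sca{\partial_tu}{u-u_\tau}$.

If $\Om\neq\R^2$, let $\zeta=\nabla^\perp(\chi\psi)$, where $\psi$ is the stream function of $u_\tau$ vanishing at $0$. By symmetry $u_\tau(0)=0$, so $\n\zeta_{H^1}\les\n{\nabla u_\tau}_\infty\les\tau^{-1/2}N$. If $\Om=\R^2$, let $\zeta=0$. The field $u-u_\tau+\zeta$ is divergence free and belongs to $H^1_0(\Om)$. Testing \eqref{ns} with it and using \eqref{poinc}, we obtain
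$$\frac12\frac d{dt}E_\tau(\om)=-\n\om_2^2+\sca\om{\om_\tau}-\Pi+O(\tau^{-1/2}NZ),\qquad\Pi=\int(u\cdot\nabla u)\cdot(u-u_\tau).$$
On the other hand, $\frac12\frac d{dt}E_\tau(\xi)=-\n\xi_2^2+\sca\xi{\xi_\tau}$. As $\sca\om{\om_\tau}\geq0$ and $\sca\xi{\xi_\tau}\les\tau^{b-1}$, it only remains to estimate $\Pi$.

The quantity $\Pi$ is a continuous function of $v=u-U$ for the norm $\n v_\ell+\n{\nabla v}_2$. We may thus assume that $v$ is smooth, divergence free and compactly supported. Let $M=U\otimes v+v\otimes U+v\otimes v$. Since $U\cdot\nabla U$ is a gradient in $L^2$, we have $\Pi=\int M:\nabla(u_\tau-u)$. If $W=U$ or $W=U_\tau$, then $(U\otimes v+v\otimes U):\nabla W$ has the form $c(|x|)\,x\cdot v$, and its integral vanishes. Therefore
$$\int M:\nabla u=\int(v\cdot\nabla U)\cdot v+\int(v\cdot\nabla v)\cdot U+\int(u\cdot\nabla v)\cdot v=0,$$
and
$$\Pi=\int v\otimes v:\nabla(U_\tau+v_\tau)+\int(U\otimes v+v\otimes U):\nabla v_\tau .$$
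Let $m=1/(2\sigma)$, so that $2/\ell+1/m=1$. We have $\n{\nabla U_\tau}_m\les\tau^{b/2-1+2\sigma}$ and $\n{\nabla v_\tau}_m\les\tau^{3\sigma-1}\n v_\ell$, which takes care of the first integral. By \eqref{Ubound}, the second one is bounded by a multiple of
$$\n v_\ell\Bigl(\n U_{L^{\ell'}(|x|<\sqrt\tau)}\n{\nabla v_\tau}_\infty+\n U_{L^m(|x|>\sqrt\tau)}\n{\nabla v_\tau}_\ell\Bigr)\les\tau^{b/2-1+2\sigma}\n v_\ell^2 .\qedhere$$
\end{proof}

\subsection*{A criterion for convergence}
The next statement contains a compactness property of the Riesz rearrangement inequality, of the type studied in \cite{BG}. We give a direct proof.

\begin{proposition}\label{crit}
Let $\mu\geq0$ and $\sigma>0$ with $\mu+\sigma<b/2$. Assume that, for large $t$, we can write $\om(t)=f(t)+\rho(t)$ with
\begin{equation}\label{decomp}
f(t)\prec\xi(t),\qquad\n{e^{s\Delta}\rho(t)}_2\les t^\mu(t+s)^{\sigma-\frac12}\quad\text{for all }s\geq0 .
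\end{equation}
Assume also that $E_\tau(\xi(t))-E_\tau(f(t))=o(t^b)$ as $t\to\infty$, for some $\tau=\tau(t)\geq t$. Then \eqref{asymp} holds. If $u$ is symmetric, we can take $d(t)=0$.
\end{proposition}

\begin{proof}
Let $t_n\to\infty$. We set $f_n(x)=t_n^{1-b/2}f(t_n,\sqrt{t_n}\,x)$ and define $\xi_n$ in the same way. The $\xi_n$ are uniformly Lipschitz and comparable to $(1+|x|)^{b-2}$. Along a subsequence they converge in $L^2$ to a radial nonincreasing function $\Xi\neq0$.

By \eqref{prec}, the integrand defining $E_\tau(\xi)-E_\tau(f)$ is nonnegative. Hence there are $s_n\in[1/4,1/2]$, which we may assume to converge to some $s$, such that $w_n=e^{s_n\Delta}f_n$ and $W_n=e^{s_n\Delta}\xi_n$ satisfy $\n{W_n}_2^2-\n{w_n}_2^2\to0$. As $w_n\prec W_n$, we have $\sca{W_n}{w_n^*}\geq\n{w_n}_2^2$, whence
$$\n{W_n-w_n^*}_2^2\leq\n{W_n}_2^2-\n{w_n}_2^2\to0 .$$
Thus $w_n^*$ tends in $L^2$ to the continuous function $e^{s\Delta}\Xi$, and there are points $x_n$ with $\liminf w_n(x_n)\geq\sca\Xi{G_s}$.

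Let $F$ be a weak limit point in $L^2$ of $f_n(\cdot+x_n)$. Then $\sca F{G_s}\geq\sca\Xi{G_s}$, while $\int_{B_r}F\leq\int_{B_r}\Xi$ for all $r$. Since $G_s$ is strictly decreasing, equality holds for all $r$. In other words, $\Xi$ is the angular average of $F$. But $\n F_2\leq\limsup\n{f_n}_2\leq\n\Xi_2$. It follows that $F=\Xi$ and that the convergence is strong.

The sequence $t_n$ being arbitrary, there are points $d(t)$ such that $\n{f(t)-\xi(t,\cdot-d(t))}_2=o(t^{(b-1)/2})$. With \eqref{decomp} for $s=0$, this gives the first limit in \eqref{asymp}. If $\om$ is symmetric, then $\Xi(\cdot-x_n)-\Xi(\cdot-Qx_n)\to0$ in $L^2$. This forces $x_n-Qx_n\to0$, so $x_n\to0$ and we can take $d=0$.

The functions $f_n$ and $\xi_n$ are bounded in $L^q$ for all $2/(2-b)<q\leq2$. By interpolation, the above convergence holds in these spaces. The Hardy-Littlewood-Sobolev inequality then gives $\n{K*f(t)-U(t,\cdot-d(t))}_p=o(t^{\frac{b-1}2+\frac1p})$ for $2/(1-b)<p<\infty$. Finally, $u\in L^p$, so $u-K*f=-\int_0^\infty\nabla^\perp e^{s\Delta}\rho\,ds$. The $L^p$ norm of this field is at most
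$$C\int_0^\infty s^{\frac1p-1}\n{e^{s\Delta/2}\rho}_2\,ds\les t^{\mu+\sigma+\frac1p-\frac12}=o\bigl(t^{\frac{b-1}2+\frac1p}\bigr).\qedhere$$
\end{proof}

\section{Asymptotics for large data in exterior domains and in the plane}\label{secmain}

\subsection*{Statement of the results}

\begin{theorem}\label{main}
Assume {\rm(H)} with $0<b<2/5$. Then the solution $u$ of \eqref{ns} is asymptotic to $U$ in the sense of \eqref{asymp}. If $u_0$ is symmetric, in particular if $\Om\neq\R^2$, then \eqref{asymp} holds with $d(t)=0$.
\end{theorem}

Applying the theorem twice, we obtain a supercritical counterpart of the main result of \cite{IKL}, without any smallness condition.

\begin{corollary}
Let $0<b<2/5$. Let $u$ and $\widetilde u$ be symmetric solutions in an exterior domain $\Om$ and in $\R^2$, whose data satisfy {\rm(H)} with the same $U_0$. Then $t^{\frac{1-b}2-\frac1p}\n{u(t)-\widetilde u(t)}_p\to0$ as $t\to\infty$, for $2/(1-b)<p<\infty$.
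\end{corollary}

\begin{remark}
Let $\alpha>0$ and $\xi_0=\alpha b\min(1,|x|^{b-2})$. The function $\xi_0-\alpha b|x|^{b-2}$ is integrable and compactly supported, so $U$ can be replaced in \eqref{asymp} by the Moore-Saffman vortex \eqref{MS}. The case $\alpha<0$ follows by reflection. Thus $U^{\alpha,b}$ attracts all its finite energy perturbations (symmetric ones if there is an obstacle), for every $\alpha\neq0$.
\end{remark}

\subsection*{Proof of Theorem \ref{main}}
The condition $b<2/5$ is equivalent to $\beta<1/2$. We put
$$S(t)=\n{\nabla u(t)}_{L^2(B)}+\n{\om(t)-e^\Delta\om(t)}_2 .$$
The theorem follows from the next two propositions, which are proved in the rest of this section.

\begin{proposition}\label{decay}
There exists $\gamma>0$ such that, for $t\geq1$,
$$N(t)\les t^{\frac{\beta-1}2},\qquad S(t)+\n{\partial_tu(t)}_2\les t^{-\frac12-\gamma},\qquad\int_t^{2t}S^2\les t^{-\beta-\gamma}.$$
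\end{proposition}

\begin{proposition}\label{split}
For every $\sigma>0$ there exists $t_1\geq1$ such that, for $t\geq t_1$, the vorticity has a decomposition \eqref{decomp} with $\mu=\beta/4$.
\end{proposition}

Let us admit them for the moment. We fix a number $\kappa$ with
$$\frac2{2-b}+\frac{2b^2}{(2-b)^2}<\kappa<2-\frac1{2-b}.$$
This is possible because the difference of the two bounds is $(2-5b)/(2-b)^2$. These inequalities are equivalent to
\begin{equation}\label{kappa}
1+\beta-\kappa\Bigl(1-\frac b2\Bigr)<b\qquad\text{and}\qquad\frac{\kappa b}2+\frac\beta4<b .
\end{equation}
Let $\sigma>0$ be small, with in particular $\beta/4+\sigma<b/2$. Let $T$ be large and $\tau=T^\kappa$.

At time $t_1$, Lemma \ref{crude} gives $E_\tau(\om-\xi)\les1+E_\tau(\eta_0)\les\tau^{2\sigma}$. By the Cauchy-Schwarz inequality for $E_\tau$, we get $D(t_1)\leq C\tau^{b/2+\sigma}$.

For $t_1\leq t\leq T$, relations \eqref{prec} and \eqref{decomp} yield
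$$\n\om_2^2-\n\xi_2^2\leq2\n\xi_2\n\rho_2+\n\rho_2^2\les t^{\frac b2+\frac\beta4+\sigma-1}.$$
By \eqref{vell} and Proposition \ref{decay}, we also have $\n v_\ell\les T^{\beta/2}\leq\tau^{b/2}$ and $NZ\les t^{\beta/2-1}$. Integrating the inequality of Lemma \ref{deficit}, we obtain
$$D(T)\leq C\Bigl(\tau^{\frac b2+\sigma}+T^{\frac b2+\frac\beta4+\sigma}+T\tau^{b-1}+T^{1+\beta}\tau^{\frac b2-1+3\sigma}+1\Bigr).$$
Moreover, at time $T$ we have $E_\tau(f)\leq E_\tau(\xi)\les\tau^b$ and $E_\tau(\rho)\les T^{\beta/2}\tau^{2\sigma}$. For small $\sigma$ it follows that
$$0\leq E_\tau(\xi)-E_\tau(f)\leq D(T)+2E_\tau(f)^{\frac12}E_\tau(\rho)^{\frac12}+E_\tau(\rho)\leq D(T)+CT^{\frac\beta4}\tau^{\frac b2+\sigma}.$$
By \eqref{kappa}, and since $\kappa>1$, all the terms in these upper bounds are $o(T^b)$ if $\sigma$ is small enough. Proposition \ref{crit} now gives Theorem \ref{main}.\qed

\subsection*{Estimates near the obstacle}
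The enstrophy is not monotone in an exterior domain. We show that, for symmetric flows, it is almost so. Let $g=-\mathbb P\Delta u$ and $P=\n g_2$.

\begin{lemma}\label{local}
Let $0<\ep<1$ and $\Sigma_\ep=P+N^\ep P^{1-\ep}$. For all $t>0$,
$$S+\n{\nabla\om}_{L^2(\Om)}\les\Sigma_\ep,\qquad\Bigl|\int(u\cdot\nabla u)\cdot g\Bigr|\les NP\,\Sigma_\ep .$$
\end{lemma}

\begin{proof}
If $\Om=\R^2$, then $P=\n{\nabla\om}_2$, the integral vanishes, and the first bound follows from the Gagliardo-Nirenberg inequality. Assume that $\Om\neq\R^2$.

\emph{Step 1.} For $0<\lambda\leq1$, we define on $\R^2$ the symmetric divergence free fields
$$z=(\lambda-\Delta)^{-1}(-\Delta u-g)\in H^1(\R^2),\qquad w=u-z .$$
Then $\nabla w=(\lambda-\Delta)^{-1}(\lambda\nabla u+\nabla g)$, so
$$\n{\nabla w}_{2/\ep}\les\n{\nabla w}_2^\ep\n{\nabla^2w}_2^{1-\ep}\les(N+\lambda^{-1/2}P)^\ep(\lambda^{1/2}N+P)^{1-\ep}.$$
We choose $\lambda=\min(1,P^2/N^2)$, or we let $\lambda\to0$ if $P=0$. With \eqref{poinc}, this gives $\n w_{H^1(B_{2R_0})}\les\Sigma_\ep$.

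By the definition of $g$, we have $\int\lambda z\cdot\zeta+\nabla z:\nabla\zeta=0$ for all divergence free $\zeta\in H^1_0(\Om)$. Since $z=-w$ on the obstacle, we can take $\zeta=z+\nabla^\perp(\chi\psi)$, where $\psi$ is the stream function of $w$ with zero mean on $B$. We get $\n{\nabla z}_2\les\n w_{H^1(B)}$. Hence $\n u_{H^1(B_{2R_0})}\les\Sigma_\ep$, again by \eqref{poinc}. The local $H^2$ estimate for the stationary Stokes system with the Dirichlet condition \cite[Ch.~IV]{Ga} then gives
\begin{equation}\label{H2}
\n u_{H^2(\Om\cap B)}\les P+\n u_{H^1(B_{2R_0})}\les\Sigma_\ep .
\end{equation}

\emph{Step 2.} We write $g=-\nabla^\perp\theta$ on $\R^2$, with $\theta$ symmetric, and we put $h=\om-\theta$. In $\Om$, the field $\nabla^\perp h=\Delta u+g$ is a gradient and is square integrable. Thus $h$ is harmonic in $\Om$. For $|x|>R_0/2$ it is the sum of a constant and of decaying harmonics, and the harmonic of order one is absent by symmetry. We normalize $\theta$ so that the constant is zero. Then $h$ has zero mean on the circles of radius larger than $R_0/2$. From \eqref{H2} and the Poincar\'e inequality we deduce that $\n h_{H^1(\Om\cap B)}\les\Sigma_\ep$. Consequently,
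$$|h(x)|+|x||\nabla h(x)|\les\Sigma_\ep|x|^{-2}\qquad\text{for }|x|\geq R_0 .$$
The Poincar\'e inequality also gives $\n\theta_{L^2(B)}\les\n\theta_{L^2(\Om\cap B)}+P\les\Sigma_\ep$, and $h=-\theta$ on the obstacle. Altogether, $\n h_2+\n{\nabla h}_{L^2(\Om)}\les\Sigma_\ep$. Since $\om=\theta+h$ and $\n{\theta-e^\Delta\theta}_2\les\n{\nabla\theta}_2=P$, the first bound follows.

Finally, $u\cdot\nabla u=\om u^\perp+\frac12\nabla|u|^2$ and $\theta\in H^1$. Therefore
$$\int(u\cdot\nabla u)\cdot g=-\int\om\,u\cdot\nabla\theta=-\int h\,u\cdot\nabla\theta .$$
By \eqref{poinc}, $\n u_{L^4(B)}\les N$ and $\int_{|x|>R_0}|u|^2|x|^{-4}\les N^2$. Hence $\n{hu}_2\les N\Sigma_\ep$, which gives the second bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{decay}]
On bounded time intervals the estimates follow from the regularity of $u$. Let $T$ be large and $\bar N=T^{(\beta-1)/2}$. We multiply the equation $\partial_tu+g+\mathbb P(u\cdot\nabla u)=0$ by $g$ and use Lemma \ref{local} with $\ep=1/2$:
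$$\tfrac12(N^2)'+P^2\leq CNP^2+CN^{3/2}P^{3/2}.$$
Thus $(N^2)'+P^2\leq CN^6$ as long as $N$ is small. By Lemma \ref{crude}, $N\les\bar N$ at some time in $[T/4,T/2]$. Since $\beta<1/2$, we have $T\bar N^4\to0$. A continuity argument then gives
\begin{equation}\label{NP}
\sup_{[T/2,2T]}N\les\bar N,\qquad\int_{T/2}^{2T}P^2\les\bar N^2 .
\end{equation}
By Lemma \ref{local} and the H\"older inequality, $\int_T^{2T}S^2\les T^\ep\bar N^2=T^{\beta-1+\ep}$ for every $\ep>0$.

We turn to the pointwise bounds. Let $p$ be large and $t\in[T/2,T]$. By \eqref{ybound}, Lemma \ref{crude} and the Gagliardo-Nirenberg inequality,
$$\n u_p\les T^{\frac{b-1}2+\frac1p}+T^{\frac\beta p}\bar N^{1-\frac2p}\les T^{1/p}\bar N .$$
By Lemma \ref{local}, $\n\om_{H^1(\Om)}\les N+P$. Hence $a=\n{\partial_tu}_2$ satisfies
\begin{equation}\label{aP}
|a-P|\leq\n{\om u}_2\les T^{1/p}\bar N(\bar N+P),
\end{equation}
where $T^{1/p}\bar N$ is small. Let $I=[T-\bar N^{-2},T]\subset[T/2,T]$. Relations \eqref{NP} and \eqref{aP} give $\int_Ia^2\les T^{2/p}\bar N^2$. The energy estimate for $\partial_tu$ reads $(a^2)'\leq CN^2a^2$. Since $\bar N^2|I|=1$, we infer that
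$$a(T)^2\les\bar N^2\int_Ia^2\les T^{2/p}\bar N^4 .$$
By \eqref{aP}, $P(T)\les T^{1/p}\bar N^2$, and Lemma \ref{local} gives $S(T)\les T^{1/p}\bar N^{2-\ep}$. Since $\beta-1<-1/2<-\beta$, it suffices to take $p$ large and $\ep$ small.
\end{proof}

\subsection*{Transport of the additional vorticity}
We shall test the vorticity equation with solutions of the backward equation
\begin{equation}\label{back}
\partial_t\vp+u\cdot\nabla\vp+\Delta\vp=0\qquad\text{in }\R^2 .
\end{equation}
They are considered on compact intervals of positive times, where $u$ is bounded, with final data in $H^1\cap L^\infty$. Thus $\vp\in C_tH^1\cap L^2_tH^2$. Multiplying \eqref{back} by $\Delta\vp$ and using $\n{\nabla\vp}_4^2\leq C\n\vp_\infty\n{\Delta\vp}_2$, we get
\begin{equation}\label{phiH2}
-\frac d{dt}\n{\nabla\vp}_2^2+\n{\nabla^2\vp}_2^2\leq C\n\vp_\infty^2N^2 .
\end{equation}
This bounds $\n{\nabla\vp}_2$ by a first power of the Reynolds number, which is too much for our purpose. The next lemma lowers the power.

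\begin{lemma}\label{grad}
Let $\vp$ solve \eqref{back} on $[t',t'']$ with $|\vp|\leq m$. Let $1<q<2$ and $\nabla u=A_q+A_2$. For $r\in\{q,2\}$, put $I_r=\int_{t'}^{t''}(t-t')^{-1/r}\n{A_r(t)}_r\,dt$. Then
$$\n{\nabla\vp(t')}_2\leq C(q)\Bigl(\n{\nabla\vp(t'')}_2+m\,I_q^{q/2}+m\,I_2\Bigr).$$
\end{lemma}

\begin{proof}
We shift the time so that $t'=0$. We write $\delta_z\vp=\vp(\cdot+z)-\vp$ and we set
$$Y(t)=\frac1t\sca\vp{(1-e^{t\Delta})\vp}=\frac1{2t}\int G_t(z)\n{\delta_z\vp(t)}_2^2\,dz .$$
Then $Y(t)\leq\n{\nabla\vp(t)}_2^2$ and $Y(0^+)=\n{\nabla\vp(0)}_2^2$. The symbol $k=(1-e^{-t|\zeta|^2})/t$ satisfies, with $y=t|\zeta|^2$,
$$t^2(\partial_tk+2|\zeta|^2k)=ye^{-y}-(1-e^{-y})+2y(1-e^{-y})\geq y-1+e^{-y}\geq0 .$$
Thus the viscous term and the explicit time dependence together contribute a nonnegative amount to $Y'$. Integrating by parts in the transport term, we find
$$Y'\geq\frac1{2t}\iint\nabla G_t(z)\cdot\delta_zu(x)\,|\delta_z\vp(x)|^2\,dx\,dz .$$
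We use $|\delta_zu(x)|\leq|z|\int_0^1|\nabla u(x+\lambda z)|\,d\lambda$, the identity $|z||\nabla G_t|=|z|^2G_t/(2t)$, and the bound $\n{\delta_z\vp}_{2r'}^2\leq(2m)^{2/r}\n{\delta_z\vp}_2^{2/r'}$. The H\"older inequality, first in $x$ and then for the measure $G_t(z)\,dz$, yields
$$Y'\geq-C\sum_{r\in\{q,2\}}t^{-1/r}\n{A_r}_r\,m^{2/r}\,Y^{1-1/r}.$$
Therefore $\bar Y=\sup Y$ satisfies $\bar Y\leq Y(t'')+C\sum_rm^{2/r}I_r\bar Y^{1-1/r}$, and the Young inequality concludes the proof.
\end{proof}

We next measure the production of vorticity at the wall.

\begin{lemma}\label{wall}
Let $\Om\neq\R^2$ and let $\vp$ be a symmetric solution of \eqref{back} on $[t_0,T]$, where $t_0\geq1$. Then, with a constant independent of $t_0$ and $T$,
\begin{multline*}
|\sca{\om(T)}{\vp(T)}-\sca{\om(t_0)}{\vp(t_0)}|\\
\les S(T)\n{\nabla\vp(T)}_2+S(t_0)\n{\nabla\vp(t_0)}_2+\int_{t_0}^TS\,\n{\nabla^2\vp}_2\,dt .
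\end{multline*}
If $\Om=\R^2$, the left-hand side vanishes for every solution $\vp$.
\end{lemma}

\begin{proof}
The last assertion is clear. Let $c(t)$ be the mean of $\vp(t)$ on $B$, and let $\widetilde\vp=\vp-\chi(\vp-c)$. This function is constant in $x$ near the obstacle, so $\nabla^\perp\widetilde\vp$ is an admissible test field in \eqref{ns}. We obtain $\frac d{dt}\sca\om{\widetilde\vp}=\sca\om{\mathcal R}$, where
$$\mathcal R=(\partial_t+u\cdot\nabla+\Delta)\widetilde\vp=\chi c'-(\vp-c)(u\cdot\nabla\chi+\Delta\chi)-2\nabla\chi\cdot\nabla\vp .$$
The field $\nabla\vp$ is symmetric. By \eqref{poinc}, $\n{\vp-c}_{H^2(B)}\les\n{\nabla^2\vp}_2$. Moreover $\n u_{L^2(B)}\les N\les1$, and $-c'$ is the mean of $u\cdot\nabla\vp+\Delta\vp$ on $B$. Hence $\mathcal R$ is supported in $B$ and $\n{\mathcal R}_2\les\n{\nabla^2\vp}_2$. Finally, $|\sca\om{\vp-\widetilde\vp}|\les S\n{\nabla\vp}_2$.
\end{proof}

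\begin{proof}[Proof of Proposition \ref{split}]
We fix $q\in(2/(2-b),2)$ such that $\nu=bq/4$ satisfies $\nu\leq\beta/4+\sigma$. Note that $\nu<1/2$. A large time $t_0$ and a small number $\delta>0$ will be chosen below. In this proof, the constants $C$ do not depend on $t_0$ and $\delta$, whereas the constants $C'$ may depend on them.

\medskip
\emph{The decomposition.} The field $u(t_0)-e^{t_0\Delta}y_0$ is divergence free and square integrable. We approximate it by a divergence free field in $C_c^\infty(\R^2)$, and obtain
$$\om(t_0)=\xi(t_0)+\eta+\curl w,\qquad\n w_2\leq\delta,\qquad\eta\in L^r\ \text{ for all }1<r\leq2 .$$
If $\Om\neq\R^2$, we take $\eta$ and $w$ symmetric. Let $\om_1$ and $\om_3$ solve $\partial_t\om_i+u\cdot\nabla\om_i=\Delta\om_i$ in $\R^2$ for $t\geq t_0$, with $\om_1(t_0)=\xi(t_0)$ and $\om_3(t_0)=\eta$. We put $\om_2=\om-\om_1-\om_3$. By Proposition \ref{cd}, $\om_1(t)\prec\xi(t)$ and
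\begin{equation}\label{om13}
\n{\om_1(t)}_q+\n{\om_3(t)}_q\leq C't^{\frac b2-1+\frac1q},\qquad\n{e^{s\Delta}\om_3(t)}_2\leq C'(t+s)^{\sigma-\frac12}\quad(s\geq0).
\end{equation}
We claim that
\begin{equation}\label{claim}
\n{e^{s\Delta}\om_2(T)}_2\leq C'\,T^\nu(T+s)^{-1/2}\qquad\text{for }T\geq4t_0,\ s\geq1 .
\end{equation}
This implies the proposition, with $f=e^\Delta\om_1$ and $\rho=e^\Delta(\om_2+\om_3)+(\om-e^\Delta\om)$. Indeed $f\prec\xi$ by convexity, and Proposition \ref{decay} gives
$$\n{e^{s\Delta}(\om-e^\Delta\om)}_2\les\min(S,N/s)\les(t+s)^{-1/2}.$$

To prove \eqref{claim}, we introduce the finite quantity
$$M(T)=\sup_{t_0\leq t\leq T}t^{\frac12-\nu}\n{e^\Delta\om_2(t)}_2 .$$
Let $T\geq4t_0$ and $s\geq1$. Let $\vp$ solve \eqref{back} on $[t_0,T]$ with $\vp(T)=e^{s\Delta}\vp_*$, where $\n{\vp_*}_2=1$. If $\Om\neq\R^2$, then $\om_2$ is symmetric, and it is enough to consider symmetric $\vp_*$. By Proposition \ref{cd} and the energy identity,
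$$\n{\vp(t)}_\infty\leq C(T-t+s)^{-1/2},\qquad\int_{t_0}^T\n{\nabla\vp}_2^2\leq\frac12,\qquad\n{\nabla\vp(T)}_2\leq Cs^{-1/2}.$$
If $s\geq T$, we put $T'=T$. If $s<T$, we choose $T'\in[T/4,T/2]$ with $\n{\nabla\vp(T')}_2^2\leq2/T$. With $m=(T+s)^{-1/2}$, we have in both cases
$$\n{\nabla\vp(T')}_2\leq Cm,\qquad|\vp|\leq Cm\ \text{ on }[t_0,T'].$$

\emph{The gradient of $\vp$.} We apply Lemma \ref{grad} on $[t',T']$, for any $t'\in[t_0,T']$, with
$$A_q=\nabla K*e^\Delta(\om_1+\om_3),\qquad A_2=\nabla K*\bigl(e^\Delta\om_2+\om-e^\Delta\om\bigr).$$
The Calder\'on-Zygmund inequality, \eqref{om13} and Proposition \ref{decay} give
$$\n{A_q(t)}_q\leq C't^{\frac b2-1+\frac1q},\qquad\n{A_2(t)}_2\leq C(M(T)+1)\,t^{\nu-\frac12}.$$
Both exponents of $t$ are negative, so we may replace $t$ by $t-t'$ in these bounds. Thus $I_q\leq C'T^{b/2}$ and $I_2\leq C(M(T)+1)T^\nu$. Since $bq/4=\nu$, we obtain
\begin{equation}\label{L}
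L:=\sup_{[t_0,T']}\n{\nabla\vp}_2\leq m\,T^\nu\bigl(CM(T)+C'\bigr).
\end{equation}

\emph{The wall term on $[t_0,T']$.} Let $J=[a,2a]\cap[t_0,T']$ with $a=2^it_0$, $i\geq0$. By \eqref{phiH2} and Proposition \ref{decay}, $\int_J\n{\nabla^2\vp}_2^2\leq L^2+Cm^2a^\beta$ and $\int_JS^2\leq Ca^{-\beta-\gamma}$. Summing over $i$, we get
\begin{equation}\label{w1}
\int_{t_0}^{T'}S\,\n{\nabla^2\vp}_2\leq Ct_0^{-\gamma/2}(L+m).
\end{equation}

\emph{The wall term on $[T',T]$.} This term occurs only if $s<T$. We multiply \eqref{phiH2} by $\lambda(t)=\min(T-t+1,T^{1-\beta})$ and integrate. Since $\lambda(T)=1$ and $|\lambda'|\leq1$,
$$\int_{T'}^T\lambda\n{\nabla^2\vp}_2^2\leq C+CT^{\beta-1}\int_{T'}^T\frac{\lambda(t)\,dt}{T-t+1}\leq C\log T .$$
On the other hand, by Proposition \ref{decay},
$$\int_{T'}^T\frac{S^2}\lambda\leq CT^{-1-2\gamma}\log T+CT^{\beta-1}T^{-\beta-\gamma}\leq CT^{-1-\gamma}.$$
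Therefore
\begin{equation}\label{w2}
\int_{T'}^TS\,\n{\nabla^2\vp}_2\leq CT^{-1/2}\leq Cm .
\end{equation}

\emph{Conclusion.} The products $\sca{\om_1}\vp$ and $\sca{\om_3}\vp$ are constant in time, and $|\sca{\om_2(t_0)}{\vp(t_0)}|\leq\delta L$. We also have $S(T)\n{\nabla\vp(T)}_2\leq C(Ts)^{-1/2}\leq Cm$ and $S(t_0)\leq Ct_0^{-\gamma/2}$. Lemma \ref{wall}, \eqref{w1} and \eqref{w2} give
$$|\sca{e^{s\Delta}\om_2(T)}{\vp_*}|\leq C(\delta+t_0^{-\gamma/2})L+Cm .$$
By \eqref{L}, this means that
\begin{equation}\label{final}
\n{e^{s\Delta}\om_2(T)}_2\leq T^\nu(T+s)^{-1/2}\Bigl(C(\delta+t_0^{-\gamma/2})M(T)+C'\Bigr).
\end{equation}
We now fix $t_0$ and $\delta$ so that $C(\delta+t_0^{-\gamma/2})\leq1/2$. Taking $s=1$ in \eqref{final}, we find $M(T)\leq M(4t_0)+\frac12M(T)+C'$. Hence $M$ is bounded, and \eqref{final} becomes \eqref{claim}.
\end{proof}

\begin{remark}
The symmetry serves to cancel the net force on the obstacle. Without it, the last term in Lemma \ref{wall} would involve $\nabla\vp$ instead of $\nabla^2\vp$. The Stokes paradox suggests that one then gains only a power of $\log t$, which cannot compensate for a power of the Reynolds number. We do not know whether Theorem \ref{main} holds for general obstacles.
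\end{remark}

\section{Asymptotics in the whole plane for all exponents}\label{secplane}

When there is no obstacle and the perturbation is localized, no restriction on $b$ is needed. The following result is an analogue, for infinite circulation, of the theorem of Gallay and Wayne.

\begin{theorem}\label{plane}
Let $\Om=\R^2$, and let $U_0$ be a monotone vortex of any order $0<b<1$. Let $u_0=U_0+K*\eta_0$, where $\eta_0\in L^\infty$ and $(1+|x|)^b\eta_0\in L^1$. Then $u$ is asymptotic to $U$ in the sense of \eqref{asymp}. If $\eta_0$ is symmetric, we can take $d(t)=0$.
\end{theorem}

\begin{proof}
Here $\om(0)\in L^2$, so that $\om\in C([0,\infty);L^2)$, $N$ is nonincreasing, and $u\in L^2_{\rm loc}([0,\infty);L^\infty)$. We write $\om=f+\rho$, where $f$ and $\rho$ solve the convection-diffusion equation with drift $u$ and with data $\xi_0$ and $\eta_0$. By Proposition \ref{cd},
$$f(t)\prec\xi(t),\qquad\n{e^{s\Delta}\rho(t)}_p\les(1+t+s)^{\frac1p-1}\quad\text{for }1\leq p\leq\infty,\ s\geq0 .$$
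In particular, \eqref{decomp} holds with $\mu=0$ and any $\sigma>0$. Moreover, $\alpha=\int\rho(t)$ is constant. Let $T$ be large and $\tau=T^6$. We write $k=k_\tau$ and $E=E_\tau$. By Proposition \ref{crit}, it is enough to show that
$$\Lambda:=E(\xi(T))-E(f(T))=o(T^b).$$

\emph{Growth of the deficit.} We have $\n\om_2^2-\n\xi_2^2\leq C(1+t)^{b/2-1}$. For $t\leq T$, \eqref{vell} gives $\n v_\ell\les T^{\beta/2}\leq\tau^{b/2}$. Since $\beta<2$ and $b/2-1+3\sigma<-1/2$, Lemma \ref{deficit} yields
\begin{equation}\label{DD}
D(T)-D(0)\leq C\bigl(T^{b/2}+T\tau^{b-1}+1\bigr)=o(T^b).
\end{equation}

\emph{Confinement of $\rho$.} We have $\n{\om(t)}_q\les(1+t)^{\frac b2-1+\frac1q}$ for $2/(2-b)<q\leq\infty$. Hence $\n{u(t)}_\infty\les(1+t)^{(b-1)/2}$. Let $R=T^{(1+b)/2}$. Since $|\rho|$ is a subsolution,
$$\frac d{dt}\int(R^2+|x|^2)^{b/2}|\rho|\leq C\bigl(R^{b-2}+R^{b-1}\n u_\infty\bigr)\n{\eta_0}_1 .$$
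Integrating in time, we obtain
\begin{equation}\label{mom}
\int|x|^b|\rho(T)|\les R^b=o(T^b).
\end{equation}

\emph{The cross term.} As $|\nabla k(z)|\leq1/(2\pi|z|)$, we have
$$|k(x-z)-k(z)|\leq h_x(z):=\Bigl|\log\frac{|x-z|}{|z|}\Bigr| .$$
The function $h_x$ has logarithmic singularities and decays like $1/|z|$. Since $b<1$, the integral $\int h_x^*(z)|z|^{b-2}dz$ is finite, and by scaling it equals $C|x|^b$. Now $f(t)\prec\xi(t)\prec\xi_0$, so \eqref{prec} gives
$$|k*f(t)(x)-k*f(t)(0)|\les|x|^b,$$
uniformly in $t$ and $\tau$. Together with \eqref{mom}, this implies
$$\sca{k*f(T)}{\rho(T)}=\alpha\,k*f(T)(0)+o(T^b),\qquad\sca{k*\xi_0}{\eta_0}=\alpha\,k*\xi_0(0)+O(1).$$
We have the identities
$$\Lambda=D(T)+2\sca{k*f(T)}{\rho(T)}+E(\rho(T)),\qquad D(0)=-2\sca{k*\xi_0}{\eta_0}-E(\eta_0),$$
in which $E(\rho(T))$ and $E(\eta_0)$ are $O(\log\tau)$. Using \eqref{DD}, we arrive at
$$0\leq\Lambda\leq2\alpha\;k*\bigl(f(T)-\xi_0\bigr)(0)+o(T^b).$$

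It remains to split $f(T)-\xi_0=\curl v(T)-\rho(T)+(\xi(T)-\xi_0)$. With $1/\ell=1/2-\sigma$, and since $\curl v$ is bounded, the three contributions satisfy
\begin{align*}
|k*\curl v(T)(0)|&\les1+\n{v(T)}_\ell\int_1^\tau s^{\sigma-1}ds\les T^{\beta/2+6\sigma},\\
|k*\rho(T)(0)|&\les\log\tau,\\
|k*(\xi(T)-\xi_0)(0)|&\leq\int_0^T\xi(s,0)\,ds+\int_\tau^{\tau+T}\xi(s,0)\,ds\les T^{b/2}.
\end{align*}
Since $\beta/2=b/(2-b)<b$, they are all $o(T^b)$ when $\sigma$ is small. Thus $\Lambda=o(T^b)$, and the theorem is proved.
\end{proof}

\end{document}
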